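\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage{hyperref}
\title{The finiteness principle for Sobolev and Zygmund spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dist}{\mathrm{dist}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}

\begin{document}
\maketitle

\begin{abstract}
Let $\max\{1,n/m\}<p<\infty$. We show that there is an integer $k=k(m,n)$ with the following property. A function $f$ on an arbitrary set $E\subset\R^n$ extends to $L^{m,p}(\R^n)$ if and only if there is a single $g\in L^p(\R^n)$ such that the restriction of $f$ to any $k$ points has an extension whose $m$-th derivatives are dominated by $g$. The same holds for inequality constraints. We deduce an explicit description of the trace space, and we prove the finiteness principle for the Zygmund classes of every order. These results come from a finiteness principle for fields of polynomials on weighted trees.
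\end{abstract}

\section{Introduction}

For $m,n\ge1$, let $L^{m,p}(\R^n)$ be the space of real-valued functions with finite seminorm
\[
\|F\|_{L^{m,p}(\R^n)}=\|\nabla^mF\|_{L^p(\R^n)}.
\]
We assume throughout that $\max\{1,n/m\}<p<\infty$, so that these functions are continuous. Their restrictions to a set $E\subset\R^n$ form the trace space $L^{m,p}(E)$, which carries the quotient seminorm.

\emph{Whitney's problem} asks how to tell whether a given $f:E\to\R$ belongs to the trace space. More generally, suppose that a closed interval $K(x)\subset\R$ is given for each $x\in E$. We call $F:\R^n\to\R$ a \emph{selection on} $S\subset E$ if $F(x)\in K(x)$ for all $x\in S$, and we ask whether there is a selection on $E$ in a given function space. This covers exact interpolation, interpolation with error bars, and interpolation by nonnegative functions.

For the space $C^{m-1,1}(\R^n)$ the answer is the \emph{finiteness principle}, conjectured by Yu.~Brudnyi and P.~Shvartsman (see \cite{BS}): it suffices to solve the problem, with a uniform bound, on the subsets of $E$ with at most $k(m,n)$ points. C.~Fefferman \cite{F} proved this for interpolation, and Fefferman, A.~Israel and G.K.~Luli \cite{FILsel} proved it for selection.

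For Sobolev spaces the literal analogue is false, because the contributions from different parts of $E$ add up. For $p>n$ and finite $E$, Fefferman, Israel and Luli \cite{FIL} showed that the trace seminorm is comparable to the $\ell^p$ norm of a list of linear functionals. They asked whether $\|f\|^p_{L^{m,p}(E)}$ is comparable to a sum $\sum_\nu\lambda_\nu\|f\|_{L^{m,p}(S_\nu)}^p$ over sets $S_\nu$ of bounded size. D.~Yang, W.~Yuan and Y.~Zhao \cite{YYZ} recently showed that this fails already for $m=n=2$. In that case there are trace formulas built from six-point functionals, due to Shvartsman \cite{Splane} for $p>2$ and to \cite{YYZ} for $p<2$.

Our main theorem says that the finiteness principle does hold in Sobolev spaces, once the bound on the norm is replaced by a pointwise majorant.

\begin{thm}\label{thm: sob}
There is an integer $k=k(m,n)$ for which the following is true. Let $E\subset\R^n$ and let $K(x)$, $x\in E$, be closed intervals. Assume that $E$ is finite or that each $K(x)$ is bounded. Let $g\in L^p(\R^n)$, and suppose that every $S\subset E$ with $\#S\le k$ has a selection $F_S\in L^{m,p}(\R^n)$ with
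\[
|\nabla^mF_S|\le g\quad\text{almost everywhere.}
\]
Then there is a selection $F$ on $E$ with $\|F\|_{L^{m,p}(\R^n)}\le C(m,n,p)\|g\|_{L^p}$.
\end{thm}

The converse is trivial: take $g=|\nabla^mF|$. So the least norm of a selection is comparable to the least norm of such a $g$.

If we also require $|F_S|\le g$, then $E$ and the closed intervals $K(x)$ may be arbitrary, and we obtain $F\in W^{m,p}(\R^n)$. Indeed, in that case $|F_S(x)|\le b(x):=C\|g\|_{L^p(x+[-1,1]^n)}$. We put $K(x)=\R$ off $E$ and apply the theorem to the intervals $K(x)\cap[-b(x),b(x)]$, $x\in\R^n$. In particular, this characterizes the traces of nonnegative functions in $W^{m,p}(\R^n)$.

For interpolation, the condition on $k$ points can be made explicit.

\begin{thm}\label{thm: trace}
Let $E\subset\R^n$ be arbitrary. A function $f:E\to\R$ lies in $L^{m,p}(E)$ if and only if there is a nonnegative $g\in L^p(\R^n)$ such that
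\begin{equation}\label{eq: peano}
\Big|\sum_{i=1}^ka_if(x_i)\Big|\le\int_{2Q}g(y)\sum_{|\alpha|=m}\Big|\sum_{i=1}^ka_i\frac{(x_i-y)^\alpha}{|x_i-y|^n}\Big|\,dy
\end{equation}
whenever $Q$ is a cube, $x_1,\dots,x_k\in E\cap Q$, and $\sum_ia_iP(x_i)=0$ for all polynomials $P$ of degree less than $m$. Moreover, $\|f\|_{L^{m,p}(E)}$ is comparable to $\inf\|g\|_{L^p}$, with constants depending only on $m,n,p$.
\end{thm}

For $n=1$ and $m+1$ points, \eqref{eq: peano} is the classical bound for a divided difference in terms of its Peano kernel.

We deduce both theorems from a finiteness principle for spaces with prescribed local oscillation. Let $\cP$ be the space of polynomials of degree \emph{at most} $m$, and let $\delta_Q$ be half the sidelength of a cube $Q$. A \emph{gauge} is a positive function $\omega$ on cubes such that, for some $s>0$ and $C_\omega\ge1$,
\begin{equation}\label{eq: gauge}
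C_\omega^{-1}(\delta_{Q'}/\delta_Q)^m\le\omega(Q')/\omega(Q)\le C_\omega(\delta_{Q'}/\delta_Q)^s\quad\text{whenever }Q'\subset Q.
\end{equation}
Let $\Lambda^\omega(\R^n)$ be the space of continuous functions with finite seminorm
\[
\|F\|_\omega=\sup_Q\ \omega(Q)^{-1}\inf_{P\in\cP}\|F-P\|_{L^\infty(Q)}.
\]

\begin{thm}\label{thm: zyg}
Let $k$, $E$ and $K$ be as in Theorem \ref{thm: sob}, and let $\omega$ be a gauge. If every $S\subset E$ with $\#S\le k$ has a selection $F_S$ with $\|F_S\|_\omega\le1$, then there is a selection $F$ on $E$ with $\|F\|_\omega\le C(m,n,s,C_\omega)$.
\end{thm}

For $\omega(Q)=\delta_Q^m$, the seminorm $\|F\|_\omega$ is comparable to $\sup_{x,h}|h|^{-m}|\Delta_h^{m+1}F(x)|$, so $\Lambda^\omega$ is the Zygmund class of order $m$. (The inhomogeneous class is covered by adding the constraints $|F(x)|\le1$.) The finiteness problem for these classes also goes back to Brudnyi and Shvartsman; see \cite{BS,Szyg2}. Shvartsman \cite{Szyg} solved it for $m=1$. To our knowledge it was open for $m,n\ge2$, even for exact interpolation.

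The proofs pass through weighted trees. J.~Carruth and Israel \cite{CI} showed that, for certain planar sets, linear extension in $L^{2,p}(\R^2)$ is equivalent to linear extension of scalar functions on a tree. The tree problem was solved in \cite{JL,YYZ}, and the planar problem in \cite{YYZ}. For general $m$ and $n$ we must attach a whole polynomial to each vertex.

Let $V$ be a finite rooted tree with set of leaves $\partial V$, and write $\pi(v)$ for the parent of $v$. Suppose that each vertex carries a cube $Q_v$, with center $x_v$ and half-side $\delta_v$, and a weight $W_v>0$, such that
\begin{equation}\label{eq: tree}
Q_v\subset Q_{\pi(v)},\qquad\delta_v=\delta_{\pi(v)}/2,\qquad W_v\ge2^{-m}W_{\pi(v)}.
\end{equation}
For a polynomial $P$ put
\[
c^v_\alpha(P)=\delta_v^{|\alpha|}\partial^\alpha P(x_v)/\alpha!,\qquad|P|_v=\sum_\alpha|c_\alpha^v(P)|.
\]
A \emph{field} on a connected set $U\subset V$ is a family $P=(P_v)_{v\in U}$ of polynomials, which lie in $\cP$ unless we say otherwise. It \emph{starts at} its value at the top vertex of $U$. We write $\Delta P_v=P_v-P_{\pi(v)}$. The \emph{norm} $\|P\|$ is the least $M$ such that $|\Delta P_v|_v\le MW_v$ on every edge of $U$.

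\begin{thm}\label{thm: tree}
There are $k_0$ and $C$, depending only on $m$ and $n$, for which the following is true. Let $K_w$, $w\in\partial V$, be closed intervals, and let $P_0\in\cP$. Suppose that for every $S\subset\partial V$ with $\#S\le k_0$ there is a field $P$ on $V$ starting at $P_0$, with $\|P\|\le1$ and $P_w(x_w)\in K_w$ for $w\in S$. Then there is a field $P$ starting at $P_0$, with $\|P\|\le C$ and $P_w(x_w)\in K_w$ for all $w\in\partial V$.
\end{thm}

The closest earlier result is the finiteness principle of Fefferman and Shvartsman \cite{FS} for Lipschitz selections on metric trees. The new difficulty is that there are $m+1$ metrics: a derivative of order $j$ may change by $W_v\delta_v^{-j}$ across an edge, and these quantities need not decay down the tree. We first treat a bounded number of constraints, by a combinatorial argument that uses the monotonicity of the ratios of these metrics (Section \ref{sec: bounded}). This lets us define a single length function on $V$, adapted to the constraints. On pieces that are short for this length we lower the dimension of the space of polynomials by division (Section \ref{sec: div}), and then we patch (Section \ref{sec: tree}).

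Several ideas are borrowed. The induction over sets of monomials comes from \cite{F}, and its use with convex constraints and on trees from \cite{FILsel,FS}. Lemma \ref{lem: div} is a quantitative form of Weierstrass--Hironaka division. The tree of B-splines in Section \ref{sec: zyg} is taken from \cite{YYZ}. The view of a Sobolev space as a union of spaces of Lipschitz type appears, for $p>n$, in \cite{Slip}.

The value of $k$ that we obtain is very large, and we make no attempt to optimize it.

\section{Preliminaries}\label{sec: prelim}

Cubes are closed and axis-parallel, and $Q(x,\delta)$ has center $x$ and half-side $\delta$. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$. Constants depend only on $m$ and $n$ unless stated otherwise. We put $D=\dim\cP$. The phrase ``any $k$ vertices'' means at most $k$ of them. We often use Helly's theorem: finitely many convex sets in $\R^d$ have a common point if any $d+1$ of them do.

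Every vertex counts as its own descendant. If $w$ is a descendant of $v$, then $[v,w]$ is the path joining them and $(v,w]=[v,w]\setminus\{v\}$.

We order multi-indices by degree, and lexicographically within each degree. This order, written $\prec$, is preserved by addition.

The norm $|\cdot|_v$ is submultiplicative and dominates the supremum norm on $Q_v$. Let $w$ be a descendant of $v$, put $\theta=\delta_w/\delta_v$, and let $P$ have degree at most $2m$. Re-expanding $P$ about $x_w$ gives $|P|_w\le|P|_v$ and
\begin{gather}
|P|_v\approx\max_\alpha\delta_v^{|\alpha|}|\partial^\alpha P(x_w)|,\qquad\text{so that}\quad|c^w_\alpha(P)|\lesssim\theta^{|\alpha|}|P|_v,\label{eq: coef1}\\
|c_\alpha^w(P)-\theta^{|\alpha|}c_\alpha^v(P)|\lesssim\theta^{|\alpha|}\max_{|\gamma|>|\alpha|}|c_\gamma^v(P)|.\label{eq: coef2}
\end{gather}
Let $J_vP$ be the Taylor polynomial of $P$ of degree $m$ at $x_v$, and define the \emph{tail} $t_v(P)=|P-J_vP|_v$.

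\begin{lem}\label{lem: tail}
Let $Z$ be a field of polynomials of degree at most $2m$ on $[v,w]$. If $t_v(Z_v)\le MW_v$ and $t_u(\Delta Z_u)\le MW_u$ for $u\in(v,w]$, then $t_w(Z_w)\lesssim MW_w$.
\end{lem}

\begin{proof}
By \eqref{eq: coef1}, $t_w(P)\lesssim(\delta_w/\delta_u)^{m+1}t_u(P)$. By \eqref{eq: tree}, $(\delta_w/\delta_u)^{m+1}W_u\le(\delta_w/\delta_u)W_w$. Now sum over $u\in[v,w]$.
\end{proof}

\section{Problems with a bounded number of constraints}\label{sec: bounded}

Let $X\subset\cP$ be a translation invariant subspace spanned by monomials. A \emph{constraint} is a condition $P_w\in Y$, where $w\in V$ and $Y\subset X$ is convex. Several constraints may be placed at one vertex.

\begin{lem}\label{lem: bounded}
There is $k_0=k_0(m,n)$ with the following property. Given $N$ constraints, suppose that any $k_0$ of them are satisfied by an $X$-valued field of norm at most $M$. Then all of them are satisfied by an $X$-valued field of norm at most $C(m,n,N)M$.
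\end{lem}

\begin{proof}
Let $q=q(m,n)$ be a large integer and put $k_0=2^{q+1}$. By induction on $N$ and scaling, we may assume that $N>k_0$ and that any $N-1$ constraints are satisfied by a field of norm at most $1$.

\emph{Reduction to a path.} Insert edges of weight zero, repeating the cube at their two ends. Fields are constant across such edges. In this way we arrange that each vertex has at most two children and that the constraints sit at distinct leaves. Descend from the root, always moving to a child with the most constraints below it. Let $u_0,\dots,u_q$ be the first $q+1$ vertices on the way at which both children have constraints below them. Delete the edges of $[u_0,u_q]$. The components of $u_0,\dots,u_q$ then contain all the constraints, and each contains at least one. Let $Y_i$ be the convex set of values at $u_i$ of fields of norm at most $1$ on the $i$-th component that satisfy its constraints.

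We use the coordinates $\partial^\alpha P(x_{u_q})$ on $X$. For $1\le i\le q$ and $0\le j\le m$, put
\[
d_{i,j}=\sum_{u\in(u_{i-1},u_i]}W_u\delta_u^{-j},\qquad
B_i=\{P\in X:|\partial^\alpha P(x_{u_q})|\le d_{i,|\alpha|}\text{ for all }\alpha\}.
\]
By \eqref{eq: coef1}, the set of differences $P_{u_i}-P_{u_{i-1}}$ of fields of norm at most $1$ lies between $C^{-1}B_i$ and $CB_i$. So it suffices to find $P_i\in Y_i$ with $P_i-P_{i-1}\in C'B_i$.

If $i<l$ and $\delta=\delta_{u_i}$, then $\delta d_{i,j+1}\le d_{i,j}$ and $\delta d_{l,j+1}\ge d_{l,j}$. Hence, for $i<l$,
\begin{equation}\label{eq: monge}
d_{i,j+1}\ge d_{l,j+1}\ \Rightarrow\ d_{i,j}\ge d_{l,j},\qquad
d_{i,j}\le d_{l,j}\ \Rightarrow\ d_{i,j+1}\le d_{l,j+1}.
\end{equation}

\emph{Choice of $D+1$ cuts.} Call $I\subset\{1,\dots,q\}$ \emph{falling for $j$} if $d_{l,j}\ge d_{i,j}$ whenever $l\in I$ and $l\le i\le\max I$. Call it \emph{rising for $j$} if $d_{l,j}\ge d_{i,j}$ whenever $l\in I$ and $\min I\le i\le l$. Both properties pass to subsets. By \eqref{eq: monge}, the first passes to smaller $j$ and the second to larger $j$. We regard every set as falling for $j=-1$.

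We claim that if $-1\le j<m$, then from a sufficiently large set $\{l_0<l_1<\cdots\}$ that is falling for $j$ we can obtain a set of any prescribed size that is falling for $j$, and rising or falling for $j+1$. Let $i_\nu$ maximize $d_{i,j+1}$ on the block $l_{\nu-1}<i\le l_\nu$. If $j\ge0$, then \eqref{eq: monge} gives $d_{i_\nu,j}\ge d_{i,j}$ for $i_\nu\le i\le l_\nu$, so the set $\{i_\nu\}$ is falling for $j$. Select the $i_\nu$ with the largest $d_{i_\nu,j+1}$, keep only the blocks on whichever side of its block has more of them, and repeat. The selected indices after which we kept the right side form a falling set for $j+1$. The others form a rising set. This proves the claim.

Apply the claim for $j=-1,0,\dots$, stopping when a rising set appears or $j+1=m$. If $q$ is large enough, we obtain a set $I$ with $\#I=D+1$ that is rising or falling for each $j=0,\dots,m$.

\emph{Helly's theorem.} Suppose that $P_i-P_{i-1}\in CB_i$ for all $i$. Define $\bar P\in X$ by taking its coordinates of degree $j$ from $P_{\max I}$ if $I$ is falling for $j$, and from $P_{\min I-1}$ otherwise. Then
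\begin{equation}\label{eq: bar}
P_i\in\bar P+CqB_l\qquad\text{whenever }l\in I,\ i\in\{l-1,l\}.
\end{equation}
Cutting between $l-1$ and $l$ for each $l\in I$ divides $\{0,\dots,q\}$ into $D+2$ intervals. For each such interval $H$, let $Z_H$ be the set of $\bar P\in X$ for which there are $P_i\in Y_i$ $(i\in H)$ that satisfy \eqref{eq: bar} and have consecutive differences in $CB_i$. This set is convex. A field satisfying all constraints but one, the exception belonging to $H$, gives a point of every $Z_{H'}$ with $H'\ne H$. So all the $Z_H$ have a common point. Concatenating the corresponding sequences gives $P_i\in Y_i$ with $P_i-P_{i-1}\in2CqB_i$ for every $i$.
\end{proof}

We fix this $k_0$ from now on. Prescribing $P_w$, or $P_w(x_w)$, is a constraint, and the lemma applies to any connected subset of $V$.

\section{Divisors}\label{sec: div}

Let $\beta_1,\dots,\beta_t$ be a possibly empty list of multi-indices of degree at most $m$, such that no $x^{\beta_i}$ is divisible by an earlier one. Let $\cA$ be the set of $\alpha$ with $|\alpha|\le m$ such that $x^\alpha$ is divisible by some $x^{\beta_i}$. Put
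\begin{align*}
X&=\operatorname{span}\{x^\alpha:|\alpha|\le m,\ \alpha\notin\cA\},\\
X_i&=\operatorname{span}\{x^\gamma:|\gamma+\beta_i|\le m,\ x^{\gamma+\beta_i}\text{ is divisible by no }x^{\beta_l}\text{ with }l<i\}.
\end{align*}
These spaces are closed under differentiation, hence translation invariant. Each $\alpha\in\cA$ is uniquely of the form $\gamma+\beta_i$ with $x^\gamma\in X_i$. Also, $J_wP\in X$ if and only if $c^w_\alpha(P)=0$ for all $\alpha\in\cA$.

\begin{defn}
A field $R$ on $U$ is an \emph{$(A,\eps,\eta)$-divisor with exponent $\beta$} if $\|R\|\le1$ and, for some positive constant multiple $\ell_w$ of $\delta_w^{|\beta|}$:
\begin{enumerate}[label={\textbf{(D\arabic*)}},left=0pt]
\item $c_\beta^w(R_w)\ge\ell_w$ and $|R_w|_w\le A\ell_w$ for all $w\in U$;
\item $|c_\alpha^w(R_w)|\le\eps\ell_w$ for all $w\in U$ and $\alpha\succ\beta$;
\item $\sum_{u\in(v,w]}W_u/\ell_u\le\eta$ for every path $[v,w]\subset U$.
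\end{enumerate}
\end{defn}

\begin{lem}[Division Lemma]\label{lem: div}
Let $R_1,\dots,R_t$ be $(A,\eps,\eta)$-divisors on $U$ with exponents $\beta_1,\dots,\beta_t$. Let $Y$ be a field on $U$ starting at $0$, with $\|Y\|\le M$, where $M\ge1$. Suppose that $\eps$ and $M\eta$ are small enough in terms of $A$. Then there are $q_{i,w}\in X_i$ such that $Z_w=Y_w+\sum_iq_{i,w}R_{i,w}$ has the following properties. The field $(J_wZ_w)$ is $X$-valued, starts at $0$, and has norm at most $C(A)M$. Moreover,
\[
t_w(Z_w)\lesssim MW_w,\qquad\sum_i|q_{i,w}|_w\le C(A)M\eta.
\]
\end{lem}

\begin{proof}
Fix $w$ and consider the linear map that sends $(q_i)\in\prod X_i$ to the coefficients $c^w_\alpha(\sum q_iR_{i,w})$, $\alpha\in\cA$. Use the basis $\ell_{i,w}^{-1}((x-x_w)/\delta_w)^\gamma$ of $X_i$, indexed by $\gamma+\beta_i$. The matrix is square, its entries are bounded by $A$, and its diagonal entries are at least $1$. The entries with $\alpha\succ\gamma+\beta_i$ are bounded by $\eps$. So it is a small perturbation of a triangular matrix, it is invertible, and
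\begin{equation}\label{eq: inv}
\sum_i\ell_{i,w}|q_i|_w\le C(A)\max_{\alpha\in\cA}\Big|c_\alpha^w\Big(\sum_iq_iR_{i,w}\Big)\Big|.
\end{equation}
Thus the condition $J_wZ_w\in X$ determines the $q_{i,w}$. They vanish at the top vertex.

We prove by induction down the tree that
\begin{equation}\label{eq: divind}
\sum_i\ell_{i,w}|\Delta q_{i,w}|_w\le C_1MW_w,\qquad t_w(\Delta Z_w)\le3MW_w,
\end{equation}
with $C_1=C_1(A)$. Suppose this holds on the path to $u=\pi(w)$. Then \textbf{(D3)} gives $\sum_i|q_{i,u}|_u\le C_1tM\eta\le1$. Lemma \ref{lem: tail} gives $t_u(Z_u)\lesssim MW_u\lesssim MW_w$, with constants independent of $C_1$. Write
\[
\Delta Z_w=T+\sum_i\Delta q_{i,w}R_{i,w},\qquad T=\Delta Y_w+\sum_iq_{i,u}\Delta R_{i,w},
\]
so that $|T|_w\le2MW_w$. The coefficients $c_\alpha^w$, $\alpha\in\cA$, vanish on both $Z_w$ and $J_uZ_u$. Hence those of $\sum_i\Delta q_{i,w}R_{i,w}$ are bounded by $|T|_w+t_u(Z_u)$. Now \eqref{eq: inv} gives the first inequality in \eqref{eq: divind}, and fixes $C_1$.

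Since $\deg\Delta q_{i,w}\le m-|\beta_i|$, only the coefficients of $R_{i,w}$ of degree greater than $|\beta_i|$ contribute to the tail of $\Delta q_{i,w}R_{i,w}$. By \textbf{(D2)},
\[
t_w(\Delta Z_w)\le(2+D\eps C_1)MW_w\le3MW_w.
\]
This completes the induction, and the bounds on $t_w(Z_w)$ and $q_{i,w}$ follow as above. Finally, \textbf{(D1)} gives $\|Z\|\le(2+AC_1)M$. Together with the bound on the tails, this bounds the norm of $(J_wZ_w)$.
\end{proof}

\subsection{Good polynomials}

Suppose that an interval $K_w$ and a number $\sigma_w\ge0$ are given at each leaf. For $M\ge1$ and $\lambda\ge0$, let $\cG_v(M,\lambda)$ be the set of $P\in\cP$ with the following property. For any $k_0$ leaves descending from $v$, there is a field $P'$ on the descendants of $v$, starting at $P$, such that $\|P'\|\le M$ and
\[
P'_w(x_w)\in K_w+[-\lambda\sigma_w,\lambda\sigma_w]\quad\text{at those leaves.}
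\]
Let $\cN_v$ be the set $\cG_v(1,0)$ formed with $[-\sigma_w,\sigma_w]$ in place of $K_w$. All these sets are convex, and $\cN_v$ is symmetric.

\begin{defn}
A connected set $U\subset V$ is \emph{$(k,A,\eps,\eta)$-prepared} for $\beta_1,\dots,\beta_t$ if the following holds for any $w_1,\dots,w_k\in U$. On the union of the paths from the top of $U$ to the $w_l$, there are $(A,\eps,\eta)$-divisors $R_i$ with exponents $\beta_i$ such that $R_{i,w_l}\in\cN_{w_l}$ for all $i,l$.
\end{defn}

\begin{lem}\label{lem: cont}
Let $U$ be $(k,A,\eps,\eta)$-prepared, with $\eps$ and $M\eta$ small in terms of $k$ and $A$. Let $v\in U$, let $w_1,\dots,w_k\in U$ be descendants of $v$, and let $P\in\cG_v(M,\lambda)$. Then there is a $(P+X)$-valued field on $\bigcup_l[v,w_l]$, starting at $P$ and of norm at most $CM$, whose value at each $w_l$ lies in $\cG_{w_l}(CM,\lambda+CM\eta)$. Here $C=C(k,A)$.

In particular, if $P\in\cN_v$, there is such a field of norm at most $C$ with values in $C\cN_{w_l}$.
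\end{lem}

\begin{proof}
For each set $S$ of $k_0$ leaves below $v$, consider the fields of norm at most $CM$ that start at $P$ and satisfy the conditions defining $\cG_v(M,\lambda)$ on $S$. Their values at $(w_1,\dots,w_k)$ form a convex subset of $\cP^k$. For suitable $C=C(k)$, any $Dk+1$ of these sets meet, by Lemma \ref{lem: bounded}. Helly's theorem yields a field $P'$ starting at $P$, with $\|P'\|\le CM$ and $P'_{w_l}\in\cG_{w_l}(CM,\lambda)$ for all $l$.

Apply Lemma \ref{lem: div} to $Y=P'-P$. We show that $(P+J_wZ_w)$ is the required field. Fix $w=w_l$ and $k_0$ leaves below it. Continue $P'_w$ and $R_{i,w}$ to fields $\tilde P$ and $\tilde R_i$ below $w$, as in the definitions of $\cG_w$ and $\cN_w$. Keep the multipliers fixed, and put
\[
\tilde Z_u=\tilde P_u+\sum_iq_{i,w}\tilde R_{i,u}.
\]
Then $\tilde Z_w=P+Z_w$, $\|\tilde Z\|\le CM$ and $t_w(\tilde Z_w)\le CMW_w$. By Lemma \ref{lem: tail}, the field $(J_u\tilde Z_u)$ has norm at most $CM$. At each chosen leaf $u$, the number $J_u\tilde Z_u(x_u)=\tilde Z_u(x_u)$ differs from $\tilde P_u(x_u)$ by at most $CM\eta\sigma_u$.
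\end{proof}

\section{The finiteness principle on trees}\label{sec: tree}

We now assume that $K_w$ has length at most $\sigma_w$ for every leaf. Then
\begin{equation}\label{eq: diff}
\cG_v(M,1)-\cG_v(M,1)\subset3M\cN_v.
\end{equation}

\begin{lem}[Main Lemma]\label{lem: main}
Let $0\le h\le D$. There are an integer $k_h$ and, for $A,M\ge1$, positive numbers $\eps=\eps(A)$, $\eta=\eta(A,M)$ and $\Lambda=\Lambda(A,M)$ with the following property. Let $U$ have top vertex $v_0$ and be $(k_h,A,\eps,\eta)$-prepared for a list with $\dim X\le h$. Let $P_0\in\cG_{v_0}(M,\lambda)$, where $\lambda+1/M\le1$. Then there is a $(P_0+X)$-valued field $P$ on $U$, starting at $P_0$, with
\[
\|P\|\le\Lambda\qquad\text{and}\qquad P_w\in\cG_w(\Lambda,\lambda+1/M)\quad\text{for all }w\in U.
\]
\end{lem}

We argue by induction on $h$. If $X=0$, Lemma \ref{lem: cont} with $k=1$ shows that the constant field works. So the lemma holds for $h=0$, with the integer $k_0$ already fixed.

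Suppose that it holds for $h-1$, with functions $\eps'\le1$, $\eta'$ and $\Lambda'$. We may assume that $\dim X=h$. Put
\[
k_h=k_{h-1}+(Dk_{h-1}+1)k_0.
\]
Until the end of Section \ref{sec: patch}, constants may depend on $A$, but not on $M$. We always take $\eps$ and $\eta$ small enough for our applications of Lemma \ref{lem: cont}.

\subsection{Basepoints and the length function}

For $v\in U$, let $\Gamma_v(M',\lambda')$ be the set of $P$ with the following property. For any $k_0$ vertices of $[v_0,v]$, there is a $(P_0+X)$-valued field on $[v_0,v]$ of norm at most $M'$, starting at $P_0$ and ending at $P$, whose value at each chosen vertex $u$ lies in $\cG_u(M',\lambda')$. Define $\Sigma_v$ in the same way, using $X$-valued fields of norm at most $1$ that start at $0$, and the sets $\cN_u$. Then $\Sigma_v$ is a bounded symmetric convex subset of $X\cap\cN_v$. Put
\[
L_v=W_v+\sup_{Z\in\Sigma_v}|Z|_v.
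\]
These objects have the following properties.
\begin{enumerate}[label={\textbf{(S\arabic*)}},left=0pt]
\item If $P,P'\in\Gamma_v(M',1)$, then $|P-P'|_v\le3M'L_v$.\label{s1}
\item If $Z\in\Sigma_w$ and $v\in[v_0,w]$, there is a field on $[v,w]$ of norm at most $C$ that starts in $C\Sigma_v$ and ends at $Z$.\label{s2}
\item If $Z\in\Sigma_v$, then for any $k_{h-1}$ descendants $w_l\in U$ of $v$ there is an $X$-valued field on $\bigcup_l[v,w_l]$ of norm at most $C$ that starts at $Z$ and has values in $C\Sigma_{w_l}$.\label{s3}
\item $L_{\pi(w)}\lesssim L_w\lesssim L_{\pi(w)}+W_w$ for $w\ne v_0$.\label{s4}
\end{enumerate}

Property \ref{s1} follows from \eqref{eq: diff}.

For \ref{s2}, apply Lemma \ref{lem: bounded} on $[v_0,w]$ with both end values prescribed. It gives fields of norm at most $C$ that satisfy any $(D+1)k_0$ of the conditions $Z_u\in\cN_u$. Now apply Helly's theorem to their values at $v$.

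For \ref{s3}, take $k_0$ vertices $u$ of $\bigcup_l[v,w_l]$. Consider the $X$-valued fields of norm at most $C$ that start at $Z$ and lie in $C\cN_u$ at these vertices. Their values at the $w_l$ form a convex set in a space of dimension at most $Dk_{h-1}$. Any $Dk_{h-1}+1$ such sets meet, by Lemma \ref{lem: cont} and the choice of $k_h$. So all of them meet. Joining these fields to the fields on $[v_0,v]$ that come from $Z\in\Sigma_v$ shows that the common values lie in $C\Sigma_{w_l}$.

Finally, \ref{s4} follows from \ref{s2}, \ref{s3} and \eqref{eq: tree}.

By Lemma \ref{lem: cont} and Helly's theorem, if $\eta$ is small we can choose a \emph{basepoint}
\[
a_v\in\Gamma_v\big(M_0,\lambda+1/(2M)\big)\qquad(v\in U),
\]
where $M_0=CM\ge2hM$. Note that $a_{v_0}=P_0$. Lemma \ref{lem: cont} continues $a_{\pi(w)}$ across one edge to an element of $\Gamma_w(CM_0,1)$. Hence \ref{s1} gives
\begin{equation}\label{eq: base}
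|a_w-a_{\pi(w)}|_w\lesssim M_0L_w.
\end{equation}

Let $\kappa>0$ be a small number, to be chosen in terms of $A$ and $M$. Define the length function
\[
\tau_w=\sum_{u\in(v_0,w]}W_u/L_u.
\]
A \emph{piece} is a connected component of one of the sets $U_j=\{w\in U:|\tau_w-j\kappa|<2\kappa\}$, $j=0,1,\dots$.

\begin{lem}\label{lem: piece}
There is $M_*=M_*(A,M)\ge M_0$ such that, for suitable $\eps,\kappa,\eta$, every piece carries a $(P_0+X)$-valued field of norm at most $M_*$ that starts at the basepoint of its top vertex and lies in $\cG_w(M_*,\lambda+1/M)$ at every vertex $w$.
\end{lem}

\subsection{Zones}

In this subsection we prove Lemma \ref{lem: piece}. Fix a piece with more than one vertex, the other case being trivial. Each of its vertices $w$ other than the top has $W_w<4\kappa L_w$. So $L_w\lesssim L_{\pi(w)}$, by \ref{s4}. With \eqref{eq: tree}, this gives $W_v\lesssim\kappa L_v$ at the top vertex as well. Thus $W_v\le L_v/2$ throughout the piece.

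Let $\gamma_1\prec\dots\prec\gamma_h$ be the exponents of the monomials in $X$. Let $C_*=C_*(A)$ be a large constant. Put $\eps_0=1/(4D)$ and, for $i=1,\dots,h$,
\[
B_i=C_*/\eps_{i-1},\qquad A_i=A+B_i^2,\qquad\eps_i=\eps'(A_i)/B_i.
\]
We require $\eps\le\min_i\eps'(A_i)$. None of these numbers depends on $M$ or $\kappa$.

The \emph{type} of a vertex $v$ is the least $i\in\{0,\dots,h\}$ such that
\[
|c^v_{\gamma_l}(Z)|\le\eps_iL_v\qquad\text{for all }Z\in\Sigma_v\text{ and }l>i.
\]
No vertex of the piece has type $0$, because $W_v\le L_v/2$. If $v$ has type $i\ge1$, then minimality and $\eps_i\le\eps_{i-1}$ give a $Z^*\in\Sigma_v$ with
\begin{equation}\label{eq: lead}
c^v_{\gamma_i}(Z^*)>\eps_{i-1}L_v,\qquad|c_\alpha^v(Z^*)|\le\eps_iL_v\quad(\alpha\succ\gamma_i).
\end{equation}

Fix a vertex $v$ of the piece, of type $i$. Write $d=|\gamma_i|$ and $\ell_u=L_v(\delta_u/\delta_v)^d$. The \emph{zone of $v$} consists of the descendants $w$ of $v$ in the piece such that $L_u\le B_i\ell_u$ for all $u\in[v,w]\setminus\{w\}$. A vertex $w$ of the zone with $L_w>B_i\ell_w$ is an \emph{exit}. Throughout the zone we have $L_w\lesssim B_i\ell_w$. Therefore, for small $\kappa$,
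\begin{equation}\label{eq: short}
\sum_{u\in(v,w]}W_u/\ell_u\le CB_i\kappa\le\eps_i.
\end{equation}

\medskip\noindent\textbf{Claim 1.} \emph{Every exit has type less than $i$.}

Let $w$ be an exit, $Z\in\Sigma_w$ and $|\alpha|\ge d$. By \ref{s2}, \eqref{eq: coef1} and \eqref{eq: short},
\[
|c_\alpha^w(Z)|\lesssim(\delta_w/\delta_v)^dL_v+\sum_{u\in(v,w]}(\delta_w/\delta_u)^dW_u\lesssim\ell_w<\eps_{i-1}L_w/C_*.
\]
For large $C_*$, the type of $w$ is therefore at most $i-1$.

\medskip\noindent\textbf{Claim 2.} \emph{The zone is $(k_{h-1},A_i,\eps'(A_i),\eta+B_i^2\kappa)$-prepared for the list $\beta_1,\dots,\beta_t,\gamma_i$.}

Take $k_{h-1}$ vertices $w_l$ of the zone. Divisors with exponents $\beta_1,\dots,\beta_t$ are obtained by restriction from $U$. Let $R$ be the field given by \ref{s3} for $Z^*$, and let $u\in[v,w]$, where $w$ is one of the $w_l$. For $\alpha\succeq\gamma_i$, \eqref{eq: coef1}, \eqref{eq: coef2}, \eqref{eq: lead} and \eqref{eq: short} give
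\[
\big|c_\alpha^u(R_u)-(\delta_u/\delta_v)^{|\alpha|}c_\alpha^v(Z^*)\big|\lesssim\eps_i\ell_u.
\]
Since $\eps_i\le\eps_{i-1}/C_*$, it follows that
\begin{equation}\label{eq: reg}
c^u_{\gamma_i}(R_u)\ge\eps_{i-1}\ell_u/2,\qquad|c_\alpha^u(R_u)|\lesssim\eps_i\ell_u\quad(\alpha\succ\gamma_i).
\end{equation}

Next we bound $\delta_u^{|\alpha|}|\partial^\alpha R_u(x_w)|$. If $|\alpha|\ge d$, we sum the increments of $R$ from $v$ down to $u$, as in Claim 1, and obtain the bound $C\ell_u$. If $|\alpha|<d$, we sum them from $w$ up to $u$. Since $R_w\in C\Sigma_w$, this gives the bound
\[
C(\delta_u/\delta_w)^dL_w+C\sum_{u'\in(u,w]}(\delta_u/\delta_{u'})^dW_{u'}\lesssim B_i\ell_u.
\]
So $|R_u|_u\lesssim B_i\ell_u$, by \eqref{eq: coef1}.

Let $C'$ be the constant in \ref{s3}. The field $R/C'$ has norm at most $1$, and it lies in $\cN_{w_l}$ at $w_l$. With the scale $\eps_{i-1}\ell_u/(2C')$, it is a divisor with parameters
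\[
\big(CB_i/\eps_{i-1},\ C\eps_i/\eps_{i-1},\ CB_i\kappa/\eps_{i-1}\big),
\]
by the last bound, \eqref{eq: reg} and \eqref{eq: short}. For large $C_*$ these are at most $A_i$, $\eps'(A_i)$ and $B_i^2\kappa$. This proves Claim 2.

\medskip
Now cover the piece by the zone of its top vertex, the zones of the exits of that zone, and so on. Each edge of the piece lies in exactly one of these zones. By Claim 1 there are at most $h$ generations, which we number from $0$. Put
\[
M_{l+1}=\max\{M_l,\ \max_i\Lambda'(A_i,M_l)\},\qquad M_*=M_h.
\]
Choose $\kappa$ and $\eta$ so small that $\eta+B_i^2\kappa\le\eta'(A_i,M_l)$ for all $i$ and all $l<h$.

Appending $\gamma_i$ to the list replaces $X$ by a proper subspace. By Claim 2, the induction hypothesis therefore applies in every zone. We apply it first with the basepoint as starting value. In a zone of generation $l\ge1$, we apply it with parameter $M_l$ and with the value already constructed at the top vertex of that zone. The second parameter of $\cG$ never exceeds
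\[
\lambda+\frac1{2M}+\sum_{l<h}\frac1{M_l}\le\lambda+\frac1M.
\]
This proves Lemma \ref{lem: piece}.

\subsection{Patching}\label{sec: patch}

Let $P^j$ be the family on $U_j$ given on each component by Lemma \ref{lem: piece}. Since it starts from a basepoint on each component, $P_w^j\in\Gamma_w(M_*,1)$. By \ref{s1},
\begin{equation}\label{eq: close}
|P_w^j-a_w|_w\le3M_*L_w.
\end{equation}
The functions $\phi_j(w)=\max\{0,1-|\tau_w/\kappa-j|\}$ sum to $1$. Define
\[
P_w=\sum_j\phi_j(w)P^j_w.
\]
This field starts at $P_0$. By convexity, $P_w\in(P_0+X)\cap\cG_w(M_*,\lambda+1/M)$.

If $W_w\ge\kappa L_w$, then \eqref{eq: base}, \eqref{eq: close} and \ref{s4} give $|\Delta P_w|_w\lesssim M_*L_w\le M_*W_w/\kappa$.

If $W_w<\kappa L_w$, then $w$ and $\pi(w)$ both lie in $U_j$ whenever $\phi_j$ is nonzero at either of them. Hence
\[
\Delta P_w=\sum_j\phi_j(\pi(w))\Delta P_w^j+\sum_j\big(\phi_j(w)-\phi_j(\pi(w))\big)(P_w^j-a_w).
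\]
Since $\sum_j|\phi_j(w)-\phi_j(\pi(w))|\lesssim W_w/(\kappa L_w)$, we again get $|\Delta P_w|_w\lesssim M_*W_w/\kappa$. The Main Lemma follows, with $\Lambda=CM_*/\kappa$.\qed

\subsection{Proof of Theorem \ref{thm: tree}}

The Main Lemma enlarges the intervals slightly, so we first shrink them. Call a field an \emph{$(S,M)$-solution} if it starts at $P_0$, has norm at most $M$, and satisfies $P_u(x_u)\in K_u$ for $u\in S$. Let $K_w(M)$ be the set of $y\in K_w$ such that, for every set $S$ of $k_0$ leaves, some $(S,M)$-solution has $P_w(x_w)=y$. This is a compact interval. By Lemma \ref{lem: bounded} and Helly's theorem, $K_w(C_0)\ne\emptyset$ for a constant $C_0\ge1$. Write
\[
K_w(2C_0)=[y_w-\rho_w,\,y_w+\rho_w].
\]
If $y'\in K_w(C_0)$, $y\in K_w(M)$ and $M\ge C_0$, then convexity gives $y'+(C_0/M)(y-y')\in K_w(2C_0)$. So $K_w(M)$ has length at most $4M\rho_w$.

Let $\#S\le k_0$ and $w\in S$. Apply Lemma \ref{lem: bounded} with the starting value and the value $P_w(x_w)=y_w$ prescribed, and then Helly's theorem in $\R^S$. We obtain a constant $C_1\ge2C_0$ and an $(S,C_1)$-solution with $P_w(x_w)=y_w$ and $P_u(x_u)\in K_u(C_1)$ for all $u\in S$. The average of these solutions over $w\in S$ takes values in
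\[
K'_u=(1-1/k_0)K_u(C_1)+y_u/k_0\qquad(u\in S).
\]
Thus, for the intervals $K'_u$ and the numbers $\sigma_u=4C_1\rho_u$, the polynomial $P_0$ lies in $\cG(C_1,0)$ at the root.

The tree $V$ is trivially prepared for the empty list, for which $X=\cP$. The Main Lemma with $A=1$ and $M=4C_1k_0$ gives a field of norm at most $C$, starting at $P_0$, with
\[
P_u(x_u)\in K_u'+[-\rho_u/k_0,\,\rho_u/k_0]\subset K_u\qquad\text{for every leaf }u.\qed
\]

\section{The finiteness principle for $\Lambda^\omega(\R^n)$}\label{sec: zyg}

We set $k=(D+1)k_0$. In this section constants may depend on $s$ and $C_\omega$. By \eqref{eq: gauge}, $\omega$ takes comparable values on intersecting cubes of comparable size.

Let $\psi$ be the $(m+3)$-fold convolution of the indicator function of $[0,1]^n$, so that $\psi\in C^{m+1}$. We index the functions $\psi(2^jx-a)$, $j\in\Z$, $a\in\Z^n$, by their supports $Q$. We denote them by $\psi_Q$ and call $j$ the generation of $Q$. Each generation is a partition of unity. The refinement identity for B-splines reads
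\begin{equation}\label{eq: refine}
\psi_Q=\sum_{Q'}b_{QQ'}\psi_{Q'},\qquad b_{QQ'}\ge0,\qquad\sum_Qb_{QQ'}=1,
\end{equation}
where $Q'\subset Q$ belongs to the generation after that of $Q$.

Let $E$ be finite and nonempty. Fix $x_0\in E$ and a generation $j_0$ whose cubes have half-side $\delta\ge\diam E$. Put $Q^*=Q(x_0,4\delta)$.

\begin{lem}\label{lem: transfer}
Let $P_0\in\cP$. Suppose that every $S\subset E$ with $\#S\le k_0$ has a selection $F_S$ with $\|F_S\|_\omega\le1$ and $|F_S-P_0|\le\omega(Q^*)$ on $Q^*$. Then there is a selection $F$ on $E$ such that $\|F\|_\omega\lesssim1$ and $F-P_0$ has compact support.
\end{lem}

\begin{proof}
Choose a generation $j_1>j_0$, with half-side $\delta'$, such that the cubes $Q(x,\delta')$, $x\in E$, are disjoint. We build a tree whose root carries $Q^*$. Its other internal vertices are the chains $v=(Q^{j_0}\supset\dots\supset Q^j)$, $j\le j_1$, of cubes of consecutive generations such that $\psi_v:=\psi_{Q^j}$ is positive somewhere on $E$. The parent of a chain is obtained by deleting its last cube. Put $Q_v=2Q^j$, and let $b_v$ be the product of the coefficients \eqref{eq: refine} along the chain. To a chain $v$ with $j=j_1$, attach a leaf with cube $Q(x,\delta')$ and interval $K(x)$ for each $x\in E$ with $\psi_v(x)>0$. Finally, let
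\[
W_v=\max\{(\delta_v/\delta_u)^m\omega(Q_u):v\text{ is a descendant of }u\}.
\]
Then \eqref{eq: tree} holds, and $W_v\approx\omega(Q_v)$.

Given $k_0$ leaves, let $S$ be the set of their centers. Take $P_0$ at the root, and a best approximation to $F_S$ on $Q_v$ at every other vertex. At the leaves, add constants so that $P_w(x_w)=F_S(x_w)$. This field has norm at most $C$. So Theorem \ref{thm: tree} gives a field $P$, starting at $P_0$ and of norm at most $C$, that satisfies the constraints at all leaves. Define
\[
\tilde F=P_0+\sum_{\text{chains }v}b_v\psi_v\,\Delta P_v.
\]
For $x\in E$, the sum telescopes by \eqref{eq: refine}, and $\tilde F(x)=\sum b_v\psi_v(x)P_v(x)$, summed over the chains with $j=j_1$. This is a convex combination. Hence $\tilde F(x)+e_x\in K(x)$ for some $|e_x|\lesssim\omega(Q(x,\delta'))$. Adding to $\tilde F$ a smooth bump of height $e_x$ in each $Q(x,\delta')$ gives a selection $F$ on $E$.

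By \eqref{eq: refine}, the $b_v$ of the chains ending in a given cube have sum at most $1$. So $F=P_0+\sum_{j=j_0}^{j_1}f_j$, where each $f_j$ has compact support and
\[
|f_j(y)|+2^{-j(m+1)}|\nabla^{m+1}f_j(y)|\lesssim\omega(Q(y,2^{-j})).
\]
Let $Q$ be any cube. If $2^{-j}\le\delta_Q$, then \eqref{eq: gauge} gives $|f_j|\lesssim(2^j\delta_Q)^{-s}\omega(Q)$ on $Q$. If $2^{-j}>\delta_Q$, then on $Q$ the function $f_j$ differs from its Taylor polynomial of degree $m$ by at most $C(2^j\delta_Q)^{m+1}(2^j\delta_Q)^{-m}\omega(Q)$. Summing over $j$ gives $\|F\|_\omega\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: zyg}]
Let $E$ be finite. For each $S$ with $\#S\le k_0$, the polynomials $P_0$ for which $F_S$ exists as in Lemma \ref{lem: transfer} form a convex set. Any $D+1$ of these sets meet, by hypothesis. So all of them meet, and the lemma applies.

Now let $E$ be infinite and the $K(x)$ bounded. Choose a finite $E_0\subset E$ such that every polynomial in $\cP$ vanishing on $E_0$ vanishes on $E$. For each finite $E'$ with $E_0\subset E'\subset E$, take a selection on $E'$ of seminorm at most $C$. Write it as $F'+P'$, where $P'\in\cP$ is a best approximation on the unit cube. By \eqref{eq: gauge}, the functions $F'$ are locally uniformly bounded and equicontinuous. The $P'$ are then uniformly bounded on $E_0$. After subtracting polynomials that vanish on $E$, we may take them bounded in $\cP$. By the Arzel\`a--Ascoli theorem the net $(F'+P')$ has a cluster point, and this is the required selection.
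\end{proof}

\section{The finiteness principle for $L^{m,p}(\R^n)$}\label{sec: sob}

In this section constants may depend on $p$. Fix $r$ with $\max\{1,n/m\}<r<p$, and let $\cM$ be the uncentered maximal operator over cubes. Let $g\in L^p$. After adding a function of arbitrarily small norm, we may assume that $g>0$. Put
\[
g_Q=\sup_{Q'\supset Q}\Big(\frac1{|Q'|}\int_{Q'}g^r\Big)^{1/r},\qquad\omega(Q)=\delta_Q^mg_Q,\qquad g^*=(\cM g^r)^{1/r}.
\]
Then $g_Q\le g^*$ on $Q$, and $\|g^*\|_{L^p}\lesssim\|g\|_{L^p}$. For $Q'\subset Q$ we have $g_Q\le g_{Q'}\lesssim(\delta_Q/\delta_{Q'})^{n/r}g_Q$. So $\omega$ is a gauge, with $s=m-n/r$.

The space $\Lambda^\omega$ is not contained in $L^{m,p}$. The next lemma bridges this gap. It is modeled on the familiar fact that traces on porous sets do not distinguish between such spaces.

\begin{lem}\label{lem: endpoint}
Let $E$ and $K$ be as in Theorem \ref{thm: sob}. Suppose that, for every cube $Q$ and every $S\subset E\cap Q$ with $\#S\le k$, there are a selection $F_S$ on $S$ and a polynomial $P$ of degree less than $m$ with
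\begin{equation}\label{eq: H}
\|F_S\|_\omega\lesssim1,\qquad|F_S-P|\lesssim\omega(Q)\text{ on }Q.
\end{equation}
Then there is a selection $F$ on $E$ with $\|F\|_{L^{m,p}(\R^n)}\lesssim\|g\|_{L^p}$.
\end{lem}

\begin{proof}
The compactness argument of the last section applies to $L^{m,p}$, with polynomials of degree less than $m$. So we may assume that $E$ is finite. By Helly's theorem and Lemma \ref{lem: transfer}, there is a selection $G$ on $E$ with $\|G\|_\omega\lesssim1$ that agrees off a compact set with a polynomial $P_0$ of degree less than $m$.

Put $\bar\omega(Q)=\sup_{Q'\subset3Q}\omega(Q')\approx\omega(Q)$. For each cube choose $P_Q\in\cP$ with $|G-P_Q|\le C_0\bar\omega(Q)$ on $3Q$, and let $H_Q$ be the constant $|\nabla^mP_Q|$. The function $G-P_0$ is bounded, while $\omega(Q)\to\infty$ as $Q$ expands. So we can fix a cube $Q^0\supset E$ with $H_{Q^0}\lesssim g_{Q^0}$. Dyadic cubes below are those obtained from $Q^0$ by bisection.

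\emph{The Whitney decomposition.} Call a dyadic cube $Q$ \emph{free} if $\#(3Q\cap E)\le1$, or if for one choice of sign
\[
G(x)\pm2C_0\bar\omega(Q)\in K(x)\qquad\text{for all }x\in3Q\cap E.
\]
In either case there is a constant $e_Q$, with $|e_Q|\le C_0\bar\omega(Q)$, such that $P_Q+e_Q$ is a selection on $3Q\cap E$. If $Q$ is free and $3Q'\subset3Q$, then $Q'$ is free. Hence the maximal free cubes form a finite partition $\cW$ of $Q^0$, in which the sidelengths of touching cubes differ by a factor of at most $2$. Take a partition of unity $\theta_Q\ge0$ on $Q^0$, with $\theta_Q$ supported in $1.1Q$ and $|\nabla^j\theta_Q|\lesssim\delta_Q^{-j}$ for $j\le m$. Define
\[
F=\sum_{Q\in\cW}\theta_Q\,(P_Q+e_Q).
\]
By convexity, $F$ is a selection on $E$. The polynomials attached to touching cubes differ by at most $C\omega(Q)$ on $Q$, so
\[
|\nabla^mF|\lesssim H_Q+g_Q\qquad\text{on each }Q\in\cW.
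\]

Call a dyadic cube \emph{bad} if it is not free and $H_Q>C_1g_Q$. Here $C_1$ is a large constant, and in particular $H_{Q^0}\le C_1g_{Q^0}$. The values of $H$ at a cube $Q$ and at its parent differ by at most $Cg_Q$. Ascend from $Q\in\cW$, $Q\ne Q^0$, to its first strict ancestor that is not bad. This gives
\begin{equation}\label{eq: sparse}
|\nabla^mF|\lesssim g^*+\sum_{Q\text{ bad}}g_Q\mathbf 1_Q\qquad\text{on }Q^0.
\end{equation}

\emph{Bad cubes.} We claim that every bad cube $Q$ contains a cube $\hat Q\in\cW$ of comparable size. By \eqref{eq: H} and Helly's theorem, there is a polynomial $P$ of degree less than $m$ with $\dist(P(x),K(x))\lesssim\omega(Q)$ for all $x\in3Q\cap E$. The polynomial $R=P-P_Q$ has $|\nabla^mR|=H_Q$, so $\sup_Q|R|\gtrsim C_1\omega(Q)$. By Markov's inequality there is a dyadic $Q'\subset Q$, with $\delta_{Q'}\approx\delta_Q$, such that $R$ has constant sign and $|R|\gtrsim C_1\omega(Q)$ on $3Q'$.

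For $x\in3Q'\cap E$, the interval $K(x)$ contains $G(x)$ and a point within $C\omega(Q)$ of $G(x)+R(x)$. So $Q'$ is free if $C_1$ is large. Neither $Q$ nor any of its ancestors is free. Hence the cube $\hat Q\in\cW$ containing $Q'$ lies in $Q$, which proves the claim.

Each cube of $\cW$ occurs as $\hat Q$ for a bounded number of bad cubes. Thus, for $0\le\varphi\in L^{p'}$,
\[
\sum_{Q\text{ bad}}g_Q\int_Q\varphi\lesssim\sum_{Q\text{ bad}}\int_{\hat Q}g^*\cM\varphi\lesssim\int g^*\cM\varphi\lesssim\|g\|_{L^p}\|\varphi\|_{L^{p'}}.
\]
By duality and \eqref{eq: sparse}, $\|\nabla^mF\|_{L^p(Q^0)}\lesssim\|g\|_{L^p}$. Finally, extend $F$ from the cube $Q^0$ to $\R^n$ with comparable seminorm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: sob}]
Suppose that $|\nabla^mF_S|\le g$. Since $mr>n$, the Sobolev inequality shows that on every cube $Q$ the function $F_S$ is within $C\omega(Q)$ of a polynomial of degree less than $m$. So \eqref{eq: H} holds, and Lemma \ref{lem: endpoint} applies. (If the original $g$ vanishes, Helly's theorem gives a polynomial selection directly.)
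\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: trace}]
Write $\Phi_\alpha(x)=x^\alpha/|x|^n$ for $|\alpha|=m$. We use Sobolev's integral representations; see \cite[Section 1.1.10]{M}. First, a compactly supported $u\in W^{m,p}(\R^n)$ equals $\sum_{|\alpha|=m}c_\alpha\,\Phi_\alpha*\partial^\alpha u$, for fixed constants $c_\alpha$. Second, for $F\in L^{m,p}(\R^n)$ and a cube $Q$, there is a polynomial $P$ of degree less than $m$ such that, for $j<m$ and almost every $y\in2Q$,
\[
|\nabla^j(F-P)(y)|\lesssim\int_{2Q}\frac{|\nabla^mF(z)|}{|y-z|^{n-m+j}}\,dz\lesssim\delta_Q^{m-j}\cM(|\nabla^mF|)(y).
\]

Suppose that $F|_E=f$. Let $\chi$ be a standard cutoff, equal to $1$ on $Q$ and supported in $2Q$, and put $u=\chi(F-P)$. Then $\sum a_if(x_i)=\sum a_iu(x_i)$ and $|\nabla^mu|\lesssim\cM(|\nabla^mF|)$. The first representation gives \eqref{eq: peano} with $g=C\cM(|\nabla^mF|)$.

Conversely, assume \eqref{eq: peano}, and fix $Q$ and $S\subset E\cap Q$ with $\#S\le k$. The Hahn--Banach theorem in $L^1(2Q,g\,dy)$ gives functions $h_\alpha$, with $|h_\alpha|\le g\mathbf 1_{2Q}$, such that $u=\sum_\alpha\Phi_\alpha*h_\alpha$ satisfies $\sum a_if(x_i)=\sum a_iu(x_i)$ for all admissible coefficients on $S$. Hence $f=P+u$ on $S$, for a polynomial $P$ of degree less than $m$.

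We check \eqref{eq: H} for $F_S=P+u$. Since $|\Phi_\alpha(x)|\le|x|^{m-n}$ and $mr>n$, H\"older's inequality gives $|u|\lesssim\omega(Q)$ on $Q$. Now let $Q'$ be any cube, and split each $h_\alpha$ into its parts inside and outside $2Q'$. The inner parts contribute at most $C\omega(Q')$ to $u$ on $Q'$, for the same reason. Since $|\nabla^{m+1}\Phi_\alpha(x)|\lesssim|x|^{-n-1}$, the contribution of the outer parts has derivatives of order $m+1$ bounded by $Cg_{Q'}/\delta_{Q'}$ on $Q'$. Taylor's theorem gives $\|u\|_\omega\lesssim1$. Lemma \ref{lem: endpoint}, with $K(x)=\{f(x)\}$, completes the proof.
\end{proof}

\end{document}
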